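\documentclass[12pt]{amsart}

\usepackage{amsmath,amssymb,latexsym}
\usepackage[T1]{fontenc}
\usepackage{enumerate}
\usepackage[a4paper,top=3cm,bottom=3cm,inner=3.5cm,outer=2.7cm]{geometry}

\def\Q{\mathbb Q}
\def\N{\mathbb N}
\def\R{\mathbb R}
\def\C{\mathfrak C}
\def\M{\widetilde{\mathfrak M}_c}
\def\J{\mathcal J}
\def\mH{\mathcal H}
\def\eps{\varepsilon}
\def\t{\widetilde}
\def\eq{^{\mathrm{eq}}}
\def\cl{\operatorname{cl}}
\def\acl{\operatorname{acl}}
\def\dcl{\operatorname{dcl}}
\def\tp{\operatorname{tp}}

\def\Ind#1#2{#1\setbox0=\hbox{$#1x$}\kern\wd0\hbox to 0pt{\hss$#1\mid$\hss}
\lower.9\ht0\hbox to 0pt{\hss$#1\smile$\hss}\kern\wd0}
\def\ind{\mathop{\mathpalette\Ind{}}\nolimits}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
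\newtheorem*{claim}{Claim}

\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem*{nota}{Notation}

\title{A type-definable group without a definable envelope}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A countable simple theory is constructed in which an infinite abelian group is type-definable although no infinite group is interpretable. Hence, in contrast to the stable and the supersimple case, a type-definable group in a simple theory need not embed into a definable group.
\end{abstract}

\maketitle

\section{Introduction}

Much of the algebraic theory of groups in simple theories rests on definable envelopes. Milliet \cite{MilEnv} showed that an abelian, nilpotent or solvable subgroup of a group definable in a simple theory is, up to finite index, contained in a definable subgroup of the same kind. Hempel \cite{Hem} derived this, as well as the nilpotency of the Fitting subgroup, from the chain condition on centralizers up to finite index in definable sections (the $\M$-condition). The groups which simplicity theory produces, such as stabilizers and connected components, are however only type-definable. Palac\'in and Wagner \cite{PalWag} treated this wider class, and obtained envelopes which are definable \emph{relative} to the ambient type-definable group. This leaves a more basic question: does the ambient group itself have an envelope? In other words, is every type-definable group in a simple theory a subgroup of a definable group? The answer is positive in stable theories by a theorem of Hrushovski \cite{HruUni}, in supersimple theories by Wagner \cite[Section 5.5]{Wag}, and for groups type-definable without parameters in small theories by Milliet \cite{MilTyp}. For simple theories in general the question has, to our knowledge, remained open.

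We answer it negatively, in the strongest possible form (Theorem \ref{Thm_Main}): \emph{there is a countable simple theory in which an infinite abelian group is type-definable, but no infinite group is interpretable.}

The example is a $\Q$-vector space with a linear map $\chi$ into a Hilbert space, of which the theory only sees bounded pieces. The type-definable group is the kernel of $\chi$. Any definable set containing the kernel contains a small ball, and the geometry of Hilbert space prevents such a ball from fitting into a group. The difficulty is to obtain a \emph{first-order} simple theory. We record $\|\chi(a)\|^2$ by a sequence of discrete approximations $c_m(a)$, the colors of $a$. If the permitted error were constant, the solvability of a finite system of color conditions would be a sharp inequality in the parameters, which no formula expresses. We therefore allow a slightly larger error on certain finite configurations, called cells, provided their parameters pass a finite test. The cells are so sparse that they do not harm simplicity. Their geometry is described in Section \ref{Sec_Cells}.

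Section \ref{Sec_Col} contains the heart of the construction (Proposition \ref{Prop_Strict}): whatever can be realized over a given structure can be realized with all relevant inequalities strict. This is an analogue of Slater's condition in convex optimization. In Section \ref{Sec_Theory} we deduce that the existentially closed structures form an elementary class, show that their theory is simple and describe forking. In the last section, we prove that all interpretable groups are finite.

Several ingredients are borrowed. The closed subspaces of Section \ref{Sec_Cells} are modelled on the self-sufficient sets of Hrushovski's amalgamation constructions \cite{HruSM}. Obtaining a simple theory by coloring a stable structure generically goes back to Chatzidakis and Pillay \cite{ChaPil}, and colorings subject to constraints were used to build counterexamples about groups in simple theories by Chernikov, Hrushovski, Kruckman, Krupi\'nski, Moconja, Pillay and Ramsey \cite{CHK} and by Chernikov \cite{Che}. That independence in Hilbert spaces is orthogonality is well known from continuous logic \cite{BBHU}.

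\begin{nota}
Vector spaces are over $\Q$. We write $e_i$ for the standard basis vectors of $\Q^I$, regard $\Q^S$ as a subspace of $\Q^I$ for $S\subseteq I$, and put $\Lambda_S=\Lambda\cap\Q^S$ for a subspace $\Lambda$ of $\Q^I$. For $\lambda$ in $\Q^I$ and an $I$-tuple $\bar a$, we let $\lambda\cdot\bar a=\sum_i\lambda_ia_i$. The \emph{height} of an integer vector is the largest absolute value of its coordinates. Interpretable always means interpretable with parameters.
\end{nota}

\section{Forms and cells}\label{Sec_Cells}

\subsection{Preliminaries} \

A \emph{form} on a vector space $A$ is a function $q\colon A\to\R_{\geq0}$ satisfying the parallelogram law. Equivalently, $q(a)=\|\chi(a)\|^2$ for some $\Q$-linear map $\chi$ from $A$ to a real Hilbert space. Sums and positive multiples of forms are forms. For a subspace $U$ of $A$ we denote by $\mH_U$ the closure of $\chi(U)$, and by $P_U$ the orthogonal projection onto $\mH_U$.

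\begin{lemma}\label{Lem_Orth}
Let $B$ and $C$ be subspaces of a vector space, carrying forms which agree on $A=B\cap C$. Then there is a unique form on $B+C$ which extends both and satisfies $P_C\chi(b)=P_A\chi(b)$ for all $b$ in $B$. We call it the \emph{orthogonal extension}.
\end{lemma}

\proof
Map $B+C$ into $\mH_A\oplus(\mH_B\ominus\mH_A)\oplus(\mH_C\ominus\mH_A)$. The condition determines all inner products $\langle\chi(b),\chi(c)\rangle$, whence uniqueness.
\qed

\medskip
Say that a finite subset of a space $\Lambda$ is \emph{determining} if it contains a basis of $\Lambda$ and the sums of any two distinct vectors of this basis.

\begin{lemma}\label{Lem_Pert}
Let $E$ be a vector space spanned by a finite set $Y$, and let $Z$ be a determining subset of a subspace $\Lambda$. For all $R,\delta>0$ there is $\beta>0$ with the following property. If $p$ is a form on $E$ with $p\leq R$ on $Y$, and $r$ is a form on $\Lambda$ with $|r-p|\leq\beta$ on $Z$, then $r$ extends to a form $p'$ on $E$ with $|p'-p|\leq\delta$ on $Y$.
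\end{lemma}

\proof
Let $z_1,\dots,z_k$ be the basis of $\Lambda$ given by $Z$, and let $\Gamma_p$ and $\Gamma_r$ be its Gram matrices for $p$ and $r$. They are bounded in terms of $R$ and close to each other. We may represent $p$ by a map $\chi$ into $\R^k\oplus\R^l$ which sends the $z_j$ to the columns of $\Gamma_p^{1/2}$. Redefine $\chi$ on the $z_j$ by the columns of $\Gamma_r^{1/2}$, and leave it unchanged on a fixed complement of $\Lambda$. We conclude since the square root is uniformly continuous on bounded sets of positive semidefinite matrices.
\qed

\subsection{Cells} \

A \emph{shape} consists of a finite nonempty set $I$, a subspace $\Lambda$ of $\Q^I$ containing no $e_i$, and nonnegative numbers $r_i$ and $s_i$ for $i$ in $I$. These numbers play no role before Section \ref{Sec_Col}. For this subsection we fix, for each $n\geq1$, a finite set $\J_n$ of shapes.

\begin{defn}
Let $B$ be a vector space in which, for each $n\geq 1$ and each shape in $\J_n$, some $I$-tuples are distinguished as the \emph{cells} of \emph{level} $n$ with that shape. Cells of different levels or shapes count as different. Let $U$ be a subspace of $B$.
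\begin{itemize}
\item A cell $\gamma$ whose shape has the subspace $\Lambda$ is \emph{free over $U$} if $\lambda\cdot\gamma\in U$ implies $\lambda\in\Lambda$.
\item A \emph{knot over $U$} is a finite nonempty set of cells of the same level, none of which is free over the span of $U$ and the entries of the others.
\item $U$ is \emph{closed}, denoted by $U\leq B$, if all cells of all knots over $U$ lie in $U$.
\item $B$ is a \emph{cell space} if there is no knot over $0$.
\end{itemize}
A subspace is always equipped with the cells which lie in it.
\end{defn}

If we delete from a knot over $U$ some cells which lie in $U$, what remains is empty or again a knot over $U$. As no $e_i$ belongs to $\Lambda$, a cell with an entry in $U$ is a knot over $U$ by itself. So \emph{a cell with one entry in a closed subspace lies in that subspace}. Similarly, in a cell space \emph{every vector is an entry of at most one cell of each level}. A knot over $U$ is a knot over every larger subspace. Hence $\leq$ is transitive and intersections of closed subspaces are closed. We write $\cl(X)$ for the smallest closed subspace containing $X$.

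For cell spaces $A\leq B$ and $A\leq C$, we denote by $B\oplus_AC$ the amalgamated direct sum, whose cells are those of $B$ and those of $C$.

\begin{lemma}\label{Lem_Sum}
$B\oplus_AC$ is a cell space. If $A\leq B_0\leq B$ and $A\leq C_0\leq C$, then $B_0+C_0$ is closed in it, and equal to $B_0\oplus_AC_0$.
\end{lemma}

\proof
For a subspace $U$ of $C$ we have $(B+U)\cap C=A+U$. Thus a knot over $B$ consisting of cells which do not lie in $B$ would be a knot over $A$ in $C$, which is impossible. So $B$ is closed, and in particular there is no knot over $0$. Now apply this to $B\oplus_AC=(B+C_0)\oplus_{C_0}C$ and to $B+C_0=B\oplus_{B_0}(B_0+C_0)$.
\qed

\medskip
A \emph{pattern} consists of a level $n$, shapes in $\J_n$ for cells $\gamma^1,\dots,\gamma^k$, with subspaces $\Lambda^1,\dots,\Lambda^k$, and linear expressions
$$\ell_i(\bar\gamma)=\sum_{j=1}^k\lambda^{ij}\cdot\gamma^j\qquad\mbox{with }\lambda^{ii}\notin\Lambda^i\qquad(1\leq i\leq k).$$
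A \emph{solution at} $(x_1,\dots,x_k)$ is a tuple $\bar\gamma$ of distinct cells of this level and these shapes with $\ell_i(\bar\gamma)=x_i$ for all $i$. There are countably many patterns, and the knots over $U$ are precisely their solutions at tuples from $U$.

\begin{lemma}\label{Lem_Fin}
Let $A\leq B$ be cell spaces. For any pattern and any $\bar x$ in $B$, there are only finitely many tuples $\bar\gamma$ of distinct cells not lying in $A$ such that $\ell_i(\bar\gamma)\in x_i+A$ for all $i$. In particular, a pattern has only finitely many solutions at $\bar x$.
\end{lemma}

\proof
Otherwise we find an infinite family of such tuples on which each coordinate is either constant or injective. Let $I_0$ be the set of injective coordinates. Choose two members $\bar\gamma$ and $\bar\delta$ such that the cells $\gamma^i$ and $\delta^i$, for $i$ in $I_0$, are all distinct. The differences $\ell_i(\bar\gamma)-\ell_i(\bar\delta)$ belong to $A$ and only involve these cells. So these cells form a knot over $A$, a contradiction. For the last assertion take $A=0$.
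\qed

\begin{cor}\label{Cor_Y}
Let $N\leq B$ be cell spaces and $X$ a subset of $B$. Let $Y(X/N)$ be the span of $X$ and of the entries of all cells which lie in $\cl(X\cup N)$ but not in $N$. Then $\cl(X\cup N)=Y(X/N)+N$ and $|Y(X/N)|\leq|X|+\aleph_0$.
\end{cor}

\proof
The closure is the union of an $\omega$-chain of subspaces, starting with the span of $X\cup N$, each obtained from its predecessor by adjoining all knots over it. Any cell lying in the union occurs in one of these knots. By Lemma \ref{Lem_Fin}, at each step at most $|X|+\aleph_0$ cells not lying in $N$ occur.
\qed

\section{Colored spaces}\label{Sec_Col}

\subsection{The constants} \

We choose the sets $\J_n$ together with some constants by recursion on $n$. Only the order of the choices matters: first the shapes, and then a precision $\beta_n$ which is very fine compared to them. Put $\beta_0=1$ and let $n\geq1$. Once $K_k$ is chosen, $Z_k(\Lambda)$ denotes the set of integer vectors in $\Lambda$ of height at most $K_k$.

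\begin{enumerate}[(C1)]
\item Take an integer $Q\geq n$ which bounds $|I|+|Z_k(\Lambda)|$ and $(|I|K_k+1)^2(R_k+2)$ for all shapes in $\J_k$ with $k<n$. Put
$$N_n=(2nQ)^{n+3},\qquad R_n=N_n+5,\qquad\eps_n=\beta_{n-1}/2.$$
\item Let $\J_n$ be the finite set of all shapes such that:
\begin{itemize}
\item $I=\{1,\dots,l\}$ with $l\leq N_n$;
\item $\Lambda$ is the preimage, under a linear map sending basis vectors to basis vectors, of a subspace of $\Q^{N_n}$ spanned by integer vectors of height at most $N_n$;
\item for each $i$ there are $m<n$ and $F\subseteq\{m+1,\dots,n-1\}$ such that $r_i\in\beta_m\N$, $r_i\leq N_n+2$ and $s_i=\beta_m+\sum_{k\in F}\eps_k$.
\end{itemize}
\item Take $K_n\geq1$ such that $Z_n(\Lambda_S)$ is determining in $\Lambda_S$ for all shapes in $\J_n$ and all $S\subseteq I$.
\item Take $L_n\geq R_n$ such that the following holds for all shapes in $\J_n$ and all $S'\subseteq S\subseteq I$. If forms $p_0$ on $\Q^S$ and $p'$ on $\Q^{S'}$ agree on $\Lambda_{S'}$ and are at most $R_n$ on the basis vectors, then some form on $\Q^S$ extends both $p'$ and the restriction of $p_0$ to $\Lambda_S$, and is at most $L_n$ on the basis vectors. (Compose the orthogonal extension with a fixed projection of $\Q^S$ onto $\Q^{S'}+\Lambda_S$.)
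\item Put $\sigma_{n,0}=\eps_n$ and $\sigma_{n,w}=\sigma_{n,w-1}^2/(32L_n)$ for $w\geq1$, and let $\delta_n=\sigma_{n,2N_n}/2$. Take a positive rational $\beta_n\leq\delta_n$ such that $4\beta_n$ satisfies Lemma \ref{Lem_Pert} for $R_n$, $\delta_n$, the standard basis of $\Q^S$ and the subset $Z_n(\Lambda_S)$ of $\Lambda_S$, for all shapes in $\J_n$ and all $S\subseteq I$.
\end{enumerate}
Observe that $\beta_n\leq\eps_n/2$, whence $\sum_{k>m}\eps_k\leq\beta_m$ for every $m$.

\subsection{Tests and tolerances} \

Fix a shape in $\J_n$ and a nonempty subset $S$ of $I$. The \emph{weight} of $S$ is
$$w(S)=|S|+\dim(\Q^S/\Lambda_S).$$
It is at most $2N_n$, and proper subsets of $S$ have smaller weight. For a form $p$ on $\Q^S$ and $i$ in $S$, we put
$$\xi_i(p)=|p(e_i)-r_i|-s_i.$$
This is a convex function of $p$.

Now let $A$ be a cell space with functions $c_m\colon A\to\beta_m\N$ for $m\geq0$, the \emph{colors}, such that $c_m(0)=0$.

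\begin{defn}
Let $\gamma$ be a cell of level $n$. We say that $\gamma$ \emph{passes the test $S$} if there is a form $p$ on $\Q^S$ such that
$$|p(\lambda)-c_n(\lambda\cdot\gamma)|\leq2\beta_n\ \mbox{ for }\lambda\in Z_n(\Lambda_S),\qquad \xi_i(p)\leq\eps_n-\sigma_{n,w(S)}\ \mbox{ for }i\in S.$$
The cell is \emph{active} if it passes the test $S$ for all nonempty $S\subseteq I$.
\end{defn}

The test $S$ depends only on $\Lambda_S$, on the numbers $r_i$ and $s_i$ for $i$ in $S$, and on the colors $c_n(\lambda\cdot\gamma)$ for $\lambda$ in $Z_n(\Lambda_S)$. It is not affected by renaming the indices.

\begin{defn}
For $a$ in $A$ and $m<n$ we define the \emph{tolerance} $t_{m,n}(a)$ by induction on $n$. Put $t_{m,m+1}(a)=\beta_m$. The pair $(a,m)$ is \emph{relieved at level $n$} if there are an active cell $\gamma$ of level $n$ and an index $i$ with
$$(\gamma_i,r_i,s_i)=(a,c_m(a),t_{m,n}(a)).$$
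In this case $t_{m,n+1}(a)=t_{m,n}(a)+\eps_n$, and otherwise $t_{m,n+1}(a)=t_{m,n}(a)$. Finally, let $t_m(a)=\lim_nt_{m,n}(a)$.

We call $A$ a \emph{colored space} if
\begin{enumerate}[(K1)]
\item there is a form $q$ on $A$ with $|q(a)-c_m(a)|\leq t_m(a)$ for all $a$ and $m$;
\item $c_n(a)\leq R_n$ for every entry $a$ of a cell of level $n$.
\end{enumerate}
\end{defn}

As $\beta_m\leq t_m(a)\leq2\beta_m$, the form $q=\lim_mc_m$ is determined by the colors. The tolerances of $a$ can be computed in any closed subspace containing $a$. So closed subspaces of colored spaces are colored spaces. If $a$ is not an entry of any cell, then $t_m(a)=\beta_m$. The inequality in (K1) always holds if $c_m(a)$ is obtained by \emph{rounding}, i.\ e.\ if $c_m(a)=\beta_m\lfloor q(a)/\beta_m\rfloor$.

We regard a colored space as a many-sorted structure with sorts
$$G_k=\{a:c_0(a)\leq k\}\qquad(k\in\N).$$
The language is countable and relational. For each choice of sorts it has symbols for the linear equations with integer coefficients, for the conditions $c_m(x)=r$, for the cells of each level and shape, and the \emph{counting predicates} ``the pattern $\kappa$ has at least $j$ solutions at $\bar x$''. By Lemma \ref{Lem_Fin}, the embeddings between colored spaces are precisely the isomorphisms onto closed subspaces.

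\begin{lemma}\label{Lem_Class}
The class of colored spaces is elementary, is closed under unions of chains and has the amalgamation property.
\end{lemma}

\proof
Since $q(\lambda\cdot\bar a)\leq(\sum_i|\lambda_i|)^2\max_iq(a_i)$, a given linear combination of elements of given sorts lies in a sort which depends only on these data. By (K2), the entries of the cells of a given level lie in a fixed sort. Moreover, each $c_m$ takes its values on $G_k$ in a fixed finite set. All this can be axiomatized, and it makes activity and the functions $t_{m,n}$ definable. Then (K2), the absence of knots over $0$ and the meaning of the counting predicates are first-order. Condition (K1) is equivalent to the inequalities
$$|c_m(a)-c_n(a)|\leq t_{m,n}(a)+2\beta_{n-1}\qquad(m<n)$$
together with the parallelogram law for each $c_n$ up to an error of $12\beta_n$. So the class is elementary. The assertion on chains is clear.

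To amalgamate $B$ and $C$ over $A$, equip $B\oplus_AC$ with the orthogonal extension and color the vectors outside $B\cup C$ by rounding. By Lemma \ref{Lem_Sum} this is a colored space in which $B$ and $C$ are closed.
\qed

\subsection{Strict realizations} \

The next proposition is the reason for the definitions above. Its proof replaces all cells of level at least $n$ by a single cell of level $n$, which turns out to be active.

\begin{prop}\label{Prop_Strict}
Let $A\leq B$ be colored spaces, and let $\bar b$ in $B$ satisfy an existential formula $\theta(\bar x)$ over $A$. Then there are a colored space $B'\geq A$ and a tuple $\bar b'$ satisfying $\theta$ in $B'$ such that:
\begin{enumerate}
\item if $b_i\notin A$ then $b'_i\notin A$;
\item $\chi(x)\notin\mH_A$ for every $x$ in $B'\setminus A$.
\end{enumerate}
Moreover, if $A$ is an ultraproduct of colored spaces $A_\nu$, then for almost all $\nu$ the corresponding formula over $A_\nu$ is satisfied in some colored space $B_\nu\geq A_\nu$.
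\end{prop}

\proof
Adding witnesses to $\bar b$, we may assume that $\theta$ is a conjunction of literals in which the counting predicates only occur negated. Let $W_0$ be the finite set consisting of $\bar b$ and the parameters of $\theta$. Choose $n\geq1$ such that $|W_0|\leq n$, such that $q\leq n$ on $W_0$, such that all levels and indices of colors in $\theta$ are less than $n$, and such that in each linear equation of $\theta$ the absolute values of the coefficients add up to at most $n$. We drop the subscript $n$ from $\eps_n$, $\beta_n$, $\delta_n$, $L_n$ and $\sigma_{n,w}$.

\medskip\noindent\emph{Step 1: the relevant colors.}
Let $V$ be the smallest set of pairs which contains $(a,m)$ for all $a$ in $W_0\setminus A$ and $m<n$, and is closed under the following rule.
\begin{quote}
If $(a,m)\in V$ and $a$ is an entry of a cell $\gamma$ of level $k$ with $m<k<n$, then $(x,k)\in V$ whenever $x\notin A$ is an entry of $\gamma$ or equal to $\lambda\cdot\gamma$ for some $\lambda$ in $Z_k(\Lambda)$, where $\Lambda$ belongs to the shape of $\gamma$.
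\end{quote}
Let $\Gamma$ be the set of cells to which the rule applies; none of them has an entry in $A$. Let $W$ consist of $W_0$ and all the entries and vectors $\lambda\cdot\gamma$ considered in the rule, whether they are in $A$ or not. With $Q$ as in (C1), each pair gives rise to at most $nQ$ pairs, and these have a larger second coordinate. Hence $|V|\leq n^2(1+nQ)^n$ and $|W|\leq n+nQ|V|$. So $|V|$ and $|W|$ are at most $N_n$, and by (K2) and (C1) we have $q\leq N_n$ on $W$. If $V$ is empty, we take $B'=A$ and there is nothing to prove. So assume it is not.

\medskip\noindent\emph{Step 2: the space $B'$ and its cells.}
Enumerate $W$ as a tuple $\bar y$. Let $\Lambda_W$ be the subspace of $\Q^W$ spanned by the integer vectors $\lambda$ of height at most $N_n$ with $\lambda\cdot\bar y\in A$, and put
$$B'=(A\oplus\Q^W)\big/\{(\lambda\cdot\bar y,-\lambda):\lambda\in\Lambda_W\}.$$
For $y$ in $W$ let $\t y$ be the image of $e_y$. There is a linear map $\pi\colon B'\to B$ which is the identity on $A$ and sends $\t y$ to $y$. We have $\t y=y$ for $y$ in $W\cap A$, and the linear relations of height at most $N_n$ among elements of $W$ lift to $B'$. This includes the equations in $\theta$ and the relations which define the vectors $\lambda\cdot\gamma$ of Step 1.

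List the distinct triples $(a,c_m(a),t_{m,n}(a))$ with $(a,m)$ in $V$ as $(a_i,r_i,s_i)_{i\in I}$, and let
$$\gamma^*=(\t a_i)_{i\in I},\qquad\Lambda=\{\lambda\in\Q^I:\lambda\cdot\gamma^*\in A\}.$$
By (C2), these data form a shape in $\J_n$. The cells of $B'$ are the cells of $A$, the lifts of the cells in $\Gamma$, and $\gamma^*$ as a cell of level $n$. The cell $\gamma^*$ is free over $A$ by definition, and a knot over $A$ among the lifted cells would be sent by $\pi$ to a knot over $A$ in $B$. Thus $B'$ is a cell space and $A\leq B'$.

\medskip\noindent\emph{Step 3: the new cell is active.}
For $\lambda$ in $\Lambda$ we have $\lambda\cdot\gamma^*=\lambda\cdot\bar a\in A$. So the tests for $\gamma^*$ only involve colors of $A$, and already make sense. Let $p_0$ be the form $\lambda\mapsto q(\lambda\cdot\bar a)$ on $\Q^I$. Call a form on $\Q^S$ \emph{admissible} if it agrees with $p_0$ on $\Lambda_S$. Since $|q-c_n|\leq2\beta$, the cell $\gamma^*$ passes the test $S$ as soon as some admissible $p$ satisfies $\xi_i(p)\leq\eps-\sigma_{w(S)}$ for all $i$ in $S$. In the other direction, (C5) gives the following for $\gamma^*$ and for every cell of $B$ of level $n$.
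\begin{itemize}
\item[$(\ast)$] If $\gamma$ passes a test $S$ of weight $w$, then there is a form $p$ on $\Q^S$ with $\xi_i(p)\leq\eps-\sigma_w/2$ for all $i$ in $S$, such that $p(\lambda)=q(\lambda\cdot\gamma)$ for all $\lambda$ in $\Q^S$ which belong to the subspace of the shape of $\gamma$.
\end{itemize}
Call $i$ in $I$ \emph{relieved} if the triple $(a_i,r_i,s_i)$ occurs at some index of an active cell of $B$ of level $n$. As $\sum_{k>n}\eps_k\leq\beta$, condition (K1) in $B$ yields $\xi_i(p_0)\leq\eps+\beta$ for all $i$, and $\xi_i(p_0)\leq\beta$ if $i$ is not relieved.

\begin{claim}
The cell $\gamma^*$ passes the test $S$ for every nonempty $S\subseteq I$.
\end{claim}

\proof
We use induction on $|S|$. Let $w=w(S)$ and $\sigma=\sigma_{w-1}$. We first show that either the test is passed, or there are a nonempty $S_1\subseteq S$ and an admissible form $p_1$ on $\Q^S$ with
\begin{equation}\label{Eq_p1}
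\xi_i(p_1)\leq\eps-\sigma/2\ \mbox{ for }i\in S_1,\qquad\xi_i(p_1)\leq\eps+\beta\ \mbox{ for }i\in S\setminus S_1.
\end{equation}
If some $i$ in $S$ is not relieved, take $S_1=\{i\}$ and the restriction of $p_0$. Otherwise, for each $i$ in $S$ let $\gamma(i)$ be the active cell of $B$ of level $n$ in which $(a_i,r_i,s_i)$ occurs. These cells do not lie in $A$. As $A\leq B$, one of them, say $\gamma$, is free over the span $U$ of $A$ and the others. Let $S_1=\{i\in S:\gamma(i)=\gamma\}$. Since our triples are distinct, we may identify $S_1$ with a set of indices of $\gamma$. Let $\Lambda'$ be the intersection of $\Q^{S_1}$ with the subspace of the shape of $\gamma$.

Suppose $\lambda\in\Lambda_S$, and let $\lambda'$ be its component in $\Q^{S_1}$. Then $\lambda'\cdot\bar a\in U$, so $\lambda'\in\Lambda'$ by freeness. Thus
$$\Lambda_S\subseteq\Lambda'\oplus\Q^{S\setminus S_1}\qquad\mbox{and}\qquad\Lambda_{S_1}\subseteq\Lambda'.$$
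Therefore the weight $w'$ of $S_1$ as a test for $\gamma$ satisfies $w'\leq w(S_1)\leq w$. If $w'=w$, then $S_1=S$ and $\Lambda'=\Lambda_S$. In this case the test $S$ for $\gamma^*$ is the very same condition as the test $S_1$ for $\gamma$, and it is passed because $\gamma$ is active. If $w'<w$, then $(\ast)$ for $\gamma$ provides a form on $\Q^{S_1}$ which agrees with $p_0$ on $\Lambda'$ and has $\xi_i\leq\eps-\sigma/2$ for $i$ in $S_1$. By Lemma \ref{Lem_Orth}, this form and the restriction of $p_0$ to $\Lambda'\oplus\Q^{S\setminus S_1}$ have a common extension $p_1$ to $\Q^S$. It is admissible and satisfies (\ref{Eq_p1}).

So assume (\ref{Eq_p1}). If $S_1=S$ we are done, as $\sigma_w\leq\sigma/32$. Otherwise $S_2=S\setminus S_1$ is nonempty and has weight less than $w$. By the induction hypothesis, $(\ast)$ and (C4), there is an admissible form $p_2$ on $\Q^S$ with
$$\xi_i(p_2)\leq L\ \mbox{ for }i\in S_1,\qquad\xi_i(p_2)\leq\eps-\sigma/2\ \mbox{ for }i\in S_2.$$
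Put $\tau=\sigma/(8L)$ and consider the admissible form $p=(1-\tau)p_1+\tau p_2$. By convexity,
\begin{align*}
\xi_i(p)&\leq\eps-\sigma/2+\tau L=\eps-3\sigma/8&&\mbox{for }i\in S_1,\\
\xi_i(p)&\leq\eps+\beta-\tau\sigma/2=\eps+\beta-2\sigma_w&&\mbox{for }i\in S_2.
\end{align*}
Both bounds are at most $\eps-\sigma_w$, so the test is passed.
\qed$_{\operatorname{claim}}$

\medskip\noindent\emph{Step 4: the form and the colors of $B'$.}
By the claim and $(\ast)$, there is an admissible form $p$ on $\Q^I$ with $\xi_i(p)<\eps$ for all $i$. It vanishes on the kernel of $\lambda\mapsto\lambda\cdot\gamma^*$, which is contained in $\Lambda$. So it induces a form on the span of $\gamma^*$, which agrees with $q$ on the intersection of this span with $A$. As $B'$ is spanned by $A$ and $\gamma^*$, Lemma \ref{Lem_Orth} gives a form on $B'$ extending both. Add to it a small positive multiple of a form which vanishes on $A$ and induces a positive definite form on $B'/A$. The resulting form $q'$ extends the form of $A$ and satisfies (2). If the multiple is small enough, we still have
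\begin{equation}\label{Eq_Strict}
|q'(\t a)-c_m(a)|<t_{m,n}(a)+\eps\qquad\mbox{for all }(a,m)\in V.
\end{equation}
Keep the colors of $A$, put $c_m(\t a)=c_m(a)$ for $(a,m)$ in $V$, and define all other colors by rounding $q'$.

Let $(a,m)\in V$ and $m<k<n$. Then $\t a$ is an entry of a cell of level $k$ if and only if $a$ is, and the former cell is the lift of the latter. By the definition of $V$, the tests for these two cells read the same colors. Hence $t_{m,n}(\t a)=t_{m,n}(a)$. Furthermore, $(\t a,m)$ is relieved at level $n$ by the active cell $\gamma^*$. So (\ref{Eq_Strict}) gives (K1). Condition (K2) holds for the lifted cells since the colors in question were copied. It holds for $\gamma^*$ since (\ref{Eq_Strict}) implies $q'(\t a_i)<R_n$. Thus $B'$ is a colored space.

Let $\bar b'$ be the lift of $\bar b$. Applying $\pi$, we see that (1) holds. The equations, colors and cells asserted by $\theta$ have been lifted, and so have the colors which $\theta$ excludes or which determine the sorts. The remaining literals are preserved because $\pi$ is linear and maps the cells of level less than $n$ injectively to cells. So $\bar b'$ satisfies $\theta$.

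\medskip\noindent\emph{Step 5: ultraproducts.}
Suppose that $A$ is an ultraproduct of the $A_\nu$, so that $q$ is the ultralimit of their forms $q_\nu$. Write $B'=A\oplus E$, and take a finite-dimensional subspace $A^0$ of $A$ such that $A^0\oplus E$ contains $\t y$ for all $y$ in $W$. Represent the inclusion of $A^0$ by linear maps $A^0\to A_\nu$. For almost all $\nu$ they are injective and preserve the colors $c_0,\dots,c_n$ of the finitely many vectors in $W\cap A$ and of the vectors $\lambda\cdot\gamma^*$ with $\lambda$ in $Z_n(\Lambda)$.

Let $B_\nu=A_\nu\oplus E$, and identify $A^0\oplus E$ with a subspace of $B_\nu$. Give $B_\nu$ the cells of $A_\nu$ and the finitely many cells of $B'$ which do not lie in $A$. Whether some of the latter form a knot over $A_\nu$ depends only on their components in $E$, so $A_\nu\leq B_\nu$. By Lemmas \ref{Lem_Pert} and \ref{Lem_Orth}, for almost all $\nu$ the form $q_\nu$ extends to a form on $B_\nu$ which satisfies the finitely many strict inequalities (\ref{Eq_Strict}). Coloring $B_\nu$ as in Step 4, we obtain a colored space by the same verification.

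The natural linear map from $B'$ to the ultraproduct of the $B_\nu$ is injective, induces a bijection between the cells, and preserves the colors of index less than $n$ of the vectors occurring in $\theta(\bar b')$. Hence $\theta$ is satisfied in this ultraproduct, and so in almost all $B_\nu$.
\qed

\section{The generic theory}\label{Sec_Theory}

\subsection{The model companion} \

\begin{theorem}\label{Thm_MC}
The existentially closed colored spaces are the models of a complete and model complete theory $T$.
\end{theorem}

\proof
By the last assertion of Proposition \ref{Prop_Strict} and \L o\'s's theorem, an ultraproduct of existentially closed colored spaces is existentially closed. Next, let $A$ be an elementary substructure of an existentially closed $A^*$, and let an existential formula over $A$ be satisfied in some $B\geq A$. It is then satisfied in an amalgam of $B$ and $A^*$, hence in $A^*$, hence in $A$. So the class is closed under ultraproducts and elementary substructures, and is therefore elementary \cite[Section 6.1]{CK}. Its theory is model complete by Robinson's test. By Lemma \ref{Lem_Class}, every colored space embeds into a model of $T$, and any two models can be amalgamated over $0$. Thus $T$ is complete.
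\qed

\medskip
From now on we work in a monster model $\C$ of $T$, with its form $q$ and the associated map $\chi$. All other sets and models are small.

\begin{cor}\label{Cor_Types} \
\begin{enumerate}
\item Any isomorphism between closed subspaces of $\C$ is elementary.
\item If $A\leq\C$ and $B\geq A$ is a colored space, then $B$ embeds over $A$ as a closed subspace of $\C$.
\item For $X\subseteq\C$ we have $\acl(X)=\cl(X)$.
\end{enumerate}
\end{cor}

\proof
The first two assertions follow from amalgamation and model completeness. Knots over a subspace are algebraic over it by Lemma \ref{Lem_Fin}, so $\cl(X)\subseteq\acl(X)$. Conversely, let $a\notin\cl(X)$. Amalgamating infinitely many copies of $\cl(Xa)$ over $\cl(X)$ and using (1) and (2), we obtain infinitely many conjugates of $a$ over $X$.
\qed

\subsection{Simplicity and forking} \

\begin{defn}
Let $A\subseteq B,C$ be closed subspaces of $\C$. We write $B\ind^*_AC$ if
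\begin{itemize}
\item $B\cap C=A$, the sum $B+C$ is closed, and each of its cells lies in $B$ or in $C$;
\item $P_C\chi(b)=P_A\chi(b)$ for all $b$ in $B$.
\end{itemize}
\end{defn}

In other words, $B+C$ is closed and is the cell space $B\oplus_AC$ with the orthogonal extension. Nothing is required of the colors outside $B\cup C$. Note that $B\ind^*_AC$ implies $\mH_B\cap\mH_C=\mH_A$.

\begin{lemma}\label{Lem_Base}
Let $A\leq N\leq\C$, let $X$ be a subset of $\C$, and put $Y=Y(X/N)$. Then $\cl(X\cup A)\ind^*_AN$ if and only if $Y\cap N\subseteq A$ and $P_N\chi(Y)\subseteq\mH_A$.
\end{lemma}

\proof
Let $B=\cl(X\cup A)$. If $B\ind^*_AN$, then $\cl(X\cup N)=B+N$ and $Y\subseteq B$, which gives both conditions. Conversely, assume them and put $B_1=Y+A$. By Corollary \ref{Cor_Y}, we have $\cl(X\cup N)=B_1\oplus_AN$ as cell spaces. As $A\leq N$, the first part of the proof of Lemma \ref{Lem_Sum} shows that $B_1$ is closed. Thus $B_1\ind^*_AN$ and $B\leq B_1$. By Lemma \ref{Lem_Sum}, the subspace $B+N$ is closed, so it equals $B_1+N$, and $B=B_1$.
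\qed

\begin{theorem}\label{Thm_Simple}
The theory $T$ is simple. For closed subspaces $A\subseteq B,C$, the type $\tp(B/C)$ does not fork over $A$ if and only if $B\ind^*_AC$.
\end{theorem}

\proof
Suppose first that $B\ind^*_AC$. We show that $\tp(B/C)$ does not divide over $A$. Let $(C_i)_{i<\omega}$ be an $A$-indiscernible sequence of copies of $C$, enumerated by isomorphisms $f_i\colon C\to C_i$, and let $N\leq\C$ contain all $C_i$. Form the abstract cell space $B\oplus_AN$ with the orthogonal extension. The map
$$g_i\colon B+C\to B\oplus_AN,\qquad b+c\mapsto b+f_i(c)$$
preserves the cells and the form, and its image is closed by Lemma \ref{Lem_Sum}. Transport the colors of $B+C$ along each $g_i$. These colorings agree with that of $N$, and also with each other. Indeed, if $g_i(b+c)=g_j(b'+c')$ with $i\neq j$, then $a=b-b'$ is in $A$ and $f_i(c+a)=f_j(c')$. By indiscernibility $c+a=c'$, and so $b+c=b'+c'$. Color all remaining vectors by rounding. Each vector now either belongs to a closed subspace which is a colored space, or is colored by rounding and is not an entry of a cell. So we have a colored space, which we embed into $\C$ over $N$. By Corollary \ref{Cor_Types}(1), the image $B'$ of $B$ satisfies $B'C_i\equiv_ABC$ for all $i$, as required.

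Now let $X$ be finite and $N$ a model. By Corollary \ref{Cor_Y}, the space $Y(X/N)$ is countable. Hence some countable $A\leq N$ satisfies the conditions of Lemma \ref{Lem_Base}, and $\tp(X/N)$ does not divide over $A$. So $T$ is simple \cite[Section 7.2]{TZ}, and forking coincides with dividing.

Finally, suppose that $\tp(B/C)$ does not fork over $A$. Let $\kappa>|B|+\aleph_0$, and let $N$ be the direct sum over $A$ of copies $(C_i)_{i<\kappa}$ of $C=C_0$, with the orthogonal extension and with the new vectors colored by rounding. Embed $N$ into $\C$ over $C$. Its partial sums $N_J=\sum_{i\in J}C_i$ are closed, so the sequence is $A$-indiscernible by Corollary \ref{Cor_Types}(1). As $\tp(B/C)$ does not divide over $A$, we may assume that $C_i\equiv_BC$ for all $i$. By Corollary \ref{Cor_Y} and Lemma \ref{Lem_Base}, there is a nonempty proper subset $J$ of $\kappa$ such that $B_1=\cl(B\cup N_J)$ satisfies $B_1\ind^*_{N_J}N$. Then $B_1+N=B_1\oplus_AN_{\kappa\setminus J}$. Take $i\notin J$. By Lemma \ref{Lem_Sum}, the sum $B+C_i$ is closed and equal to $B\oplus_AC_i$. Moreover, for $b$ in $B$ we have
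$$P_{C_i}\chi(b)=P_{C_i}P_N\chi(b)=P_{C_i}P_{N_J}\chi(b)=P_A\chi(b).$$
Thus $B\ind^*_AC_i$, and whence $B\ind^*_AC$.
\qed

\section{Groups in the generic theory}\label{Sec_Groups}

For this section we fix a model $M$ and a group $D$ interpretable over $M$. We write $\ind$ for forking independence in $\C\eq$, and for $d$ in $D$ we put
$$A_d=\acl\eq(Md)\cap\C.$$
This is a closed subspace containing $M$. We need the basic properties of generic elements, see \cite{Pil} or \cite[Section 4.1]{Wag}.

\begin{fact}\label{Fact_Gen}
For every set $X\supseteq M$, the group $D$ has an element which is generic over $X$. An element $d$ is generic over $X$ if and only if it is generic over $M$ and $d\ind_MX$. In this case $d^{-1}e$ and $ed$ are generic over $X$ for all $e$ in $D\cap\dcl\eq(X)$. If $D$ is infinite, generic elements are not algebraic over $M$.
\end{fact}

We first show that generic elements are controlled by their real algebraic closure. The point is that three pairwise orthogonal subspaces of a Hilbert space cannot satisfy a nontrivial linear relation.

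\begin{lemma}\label{Lem_Gen}
If $d$ is generic over $M$, then $d\in\acl\eq(A_d)$.
\end{lemma}

\proof
Take $d_1$ generic over $Md$, and put $d_2=d_1^{-1}d$. Then $d_1$, $d_2$ and $d$ are pairwise independent over $M$. Choose successively models $M_1$, $M_2$ and $M_3$ containing $M$, with $d_1\in M_1\eq$, $d_2\in M_2\eq$ and $d\in M_3\eq$, such that
$$M_1\ind_{Md_1}d_2d,\qquad M_2\ind_{Md_2}M_1d,\qquad M_3\ind_{Md}M_1M_2.$$
By transitivity these models are pairwise independent over $M$. By Theorem \ref{Thm_Simple}, the subspace $C=M_1+M_2$ is closed, and $\mH_{M_3}\ominus\mH_M$ is orthogonal to $\mH_C$. In particular $\mH_C\cap\mH_{M_3}=\mH_M$.

Next, choose models $M_4$ and $M_5$ which contain $C$ and are independent over $C$, so that $\mH_{M_4}\cap\mH_{M_5}=\mH_C$. Choose also a model $M_6\supseteq M$ with $d\in M_6\eq$ and $M_6\ind_{Md}M_3$, so that $M_3\cap M_6\subseteq A_d$. As $d=d_1d_2$, we have $d\in M_j\eq$ for all $j$ in $\{3,4,5,6\}$. Let $N$ be a model containing all the $M_j$.

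By extension, there is a finite real tuple $\bar b$ with $d\in\dcl\eq(\bar b)$ and $\bar b\ind_{Md}N$. Put $Y=Y(\bar b/N)$. For $j$ in $\{3,4,5,6\}$ we have $\bar b\ind_{M_j}N$. So Theorem \ref{Thm_Simple} and Lemma \ref{Lem_Base} yield
$$Y\cap N\subseteq M_3\cap M_6\subseteq A_d,\qquad P_N\chi(Y)\subseteq\mH_{M_3}\cap\mH_{M_4}\cap\mH_{M_5}=\mH_M.$$
By the same two results, $\bar b\ind_{A_d}N$. Since $d$ is definable both over $\bar b$ and over $N$, it is algebraic over $A_d$.
\qed

\begin{theorem}\label{Thm_NoGroup}
Every group interpretable in $T$ is finite.
\end{theorem}

\proof
Assume towards a contradiction that $D$ is infinite, and let $d$ be generic over $M$. By Lemma \ref{Lem_Gen} there is some $u$ in $A_d\setminus M$. Take a formula $\varphi(x,y)$ over $M$ which holds of $(u,d)$, implies $y\in D$, and has only finitely many solutions $x$ for every $y$. Write $d=f(\bar b)$ for a definable function $f$ and a real tuple $\bar b$. By model completeness, $\varphi(x,f(\bar z))$ is equivalent to an existential formula over $M$. We apply Proposition \ref{Prop_Strict} to it, and embed the resulting space into a model of $T$ and thus into $\C$ over $M$. This gives a closed subspace $B\geq M$, an element $e$ of $D\cap\dcl\eq(B)$ and a vector $u'$ in $B\setminus M$ which is algebraic over $Me$, such that
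\begin{equation}\label{Eq_Pos}
\chi(x)\notin\mH_M\qquad\mbox{for all }x\in B\setminus M.
\end{equation}

Now take $g$ generic over $B$, and put $h=g^{-1}e$. Both $g$ and $h$ are generic over $M$ and independent from $B$ over $M$. Hence $A_g\ind^*_MB$ and $A_h\ind^*_MB$. By Lemma \ref{Lem_Gen}, the element $g$ is algebraic over $A_g$, so $h$ is algebraic over the closed subspace $A_g+B$. Thus $A_h\subseteq A_g+B$.

Let $x'\in A_h$, and write $x'=x+b$ with $x$ in $A_g$ and $b$ in $B$. Then
$$\chi(b)=P_B\chi(x')-P_B\chi(x)=P_M\chi(x')-P_M\chi(x)\in\mH_M,$$
so $b\in M$ by (\ref{Eq_Pos}). Therefore $A_h\subseteq A_g$. By Lemma \ref{Lem_Gen} applied to $h$, the product $e=gh$ is algebraic over $A_g$, and hence so is $u'$. But then $u'$ belongs to $A_g\cap B=M$, which is the desired contradiction.
\qed

\medskip
We can now put everything together.

\begin{theorem}\label{Thm_Main}
There is a complete simple theory in a countable language in which an infinite abelian group is type-definable without parameters, but no infinite group is interpretable.
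\end{theorem}

\proof
Take the theory $T$, and let $H=\{a\in\C:q(a)=0\}$ be the kernel of $\chi$. Since $|q-c_m|\leq2\beta_m$ for all $m$, we have
$$H=\{a\in G_2:c_m(a)\leq2\beta_m\mbox{ for all }m\}.$$
So $H$ is type-definable in the sort $G_2$, and its group law is the restriction of the definable relation $x+y=z$ on that sort. The vector space $\Q$, without cells and with all colors equal to $0$, is a colored space. By Corollary \ref{Cor_Types}(2) it embeds into $H$, so $H$ is infinite. We conclude by Theorems \ref{Thm_Simple} and \ref{Thm_NoGroup}.
\qed

\begin{remark}
The structure induced on the sort $G_2$ is interpretable in $T$, and $H$ is type-definable in it. So the theory in Theorem \ref{Thm_Main} can be taken to be one-sorted.
\end{remark}

\begin{cor}
There is an infinite abelian group $H$, type-definable in a simple theory, such that no infinite subgroup of $H$ embeds into an interpretable group, even after naming parameters. In particular, the relatively definable envelopes of abelian, nilpotent and solvable subgroups obtained in \cite{PalWag} cannot in general be replaced by definable ones.
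\end{cor}

\end{document}
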